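\documentclass{amsart}
\usepackage{amssymb}
\title[The obstacle problem for the $p$-Laplacian]{The Obstacle Problem for the $p$-Laplacian --
Regularity of the Free Boundary by Intersection-Comparison}
\author{Claude}
\date{Autonomous unpublished manuscript}
\thanks{$2020$ {\it Mathematics Subject Classification.\/} Primary 35R35, Secondary 35J92.}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\def\R{{\bf R}}
\def\C{{\bf C}}
\def\D{{\mathcal D}}
\def\Div{\operatorname{div}}

\begin{document}
\begin{abstract}
For the obstacle problem $\Delta_p u=\chi_{\{u>0\}}$, $u\ge 0$, where $1<p<\infty$, we prove in two dimensions that the blow-up limit at every free boundary point is unique and homogeneous. The free boundary is a $C^\infty$-curve near each point where the contact set has positive upper density, and the remaining points lie locally on a $C^1$-curve. In place of a monotonicity formula we count intersections of the solution with homogeneous solutions and with its own mirror images.\\
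In four and more dimensions we show that positive density does not imply regularity for any $p<2$.
\end{abstract}
\maketitle

\section{Introduction}

The subject of this paper is the free boundary in the problem
\begin{equation}\label{obst}
\Delta_p u:=\Div(|\nabla u|^{p-2}\nabla u)=\chi_{\{u>0\}},\qquad u\ge 0\qquad\hbox{in }\Omega,
\end{equation}
where $1<p<\infty$ and $\Omega\subset\R^n$ is open. Solutions minimize $\int(\frac1p|\nabla u|^p+u)$ among non-negative functions. They describe a membrane with a power-law energy pressed against a plane, or the concentration in a reaction of order zero with nonlinear diffusion. In the latter case the contact set $\{u=0\}$ is called the dead core (see \cite{diaz}).

For $p=2$ there is the well-known alternative of L.A. Caffarelli (\cite{caff1}, \cite{caff2}; see \cite{KN} for higher regularity and \cite{sakai} for finer results in the plane). Either the free boundary is smooth near a given point, or the contact set has density zero there. In both cases the blow-up limit is unique, and the points of the second kind lie locally on a $C^1$-manifold.

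For $p\ne2$ the ellipticity degenerates along the whole free boundary, and much less is known. L. Karp, T. Kilpel\"ainen, A. Petrosyan and H. Shahgholian \cite{KKPS} found the exact growth rate of $u$ and deduced that the free boundary is porous. K. Lee and H. Shahgholian \cite{LS} showed for $p>2$ that it has locally finite $(n-1)$-dimensional Hausdorff measure. J. Andersson \cite{andersson} proved, again for $p>2$, that it is a $C^{1,\beta}$-graph near {\em almost every} one of its points. For curved obstacles, A. Figalli, B. Krummel and X. Ros-Oton \cite{FKR} obtained rectifiability under a concavity condition, and they constructed free boundaries with a corner. To our knowledge it has remained open, for every $n\ge2$ and every $p\ne2$, whether Caffarelli's alternative holds for (\ref{obst}), and whether blow-up limits are unique, or even homogeneous, at all points.

We answer these questions affirmatively {\em in two dimensions, for all $1<p<\infty$} (cf. Theorem \ref{main} and Theorem \ref{smooth}). We also show that the alternative is {\em false} for $n\ge4$ and every $1<p<2$: there is a homogeneous solution in $\R^4$ whose contact set is a solid double cone (cf. Theorem \ref{cone}). We do not decide the case $n=3$, nor the case $p>2$, $n\ge4$.

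Two tools of the classical theory are missing here. Second derivatives are not scale invariant and do not satisfy a homogeneous linear equation, so the usual proof that global solutions are convex breaks down. Moreover, no counterpart of the monotonicity formula of \cite{weiss} is known. There are also new homogeneous solutions when $p$ is large (see Remark \ref{new}).

Our starting point is the work of H. Shahgholian and G.S. Weiss \cite{SW} on the two-phase membrane problem. They compare a solution with its mirror image in a half-disk, and thereby prevent the blow-ups from turning without any rate of convergence. They also point out that this requires little beyond reflection invariance, once the possible limits are known. Proposition \ref{reflect} is a version of their argument which allows several intersections. For limits with many maxima we use it to exclude repeated turning, in the manner of X.-Y. Chen, H. Matano and L. V\'eron \cite{CMV}.

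The possible limits are found by comparison as well. A gradient bound of Modica type (\cite{modica}, \cite{CGS}) confines the set where a global solution exceeds a one-dimensional solution to a strip, and this gives convexity of the contact set (Theorem \ref{global}). Homogeneity follows by comparing $u$ at each point with the homogeneous solution which has the same gradient there (Theorem \ref{homog}). Comparison with a family of tangent model solutions goes back to H. Hopf's theorem on spheres of constant mean curvature; see \cite{GM} for a general form.

\section{Notation and Technical tools}

We write $B_r(y)$ for the open ball, $B_r=B_r(0)$, and
$$q=\frac1{p-1},\qquad p'=1+q,\qquad A(\zeta)=|\zeta|^{p-2}\zeta,\qquad V_u=A(\nabla u).$$
A {\em solution} is a function $u\in W^{1,p}_{\rm loc}(\Omega)$ satisfying (\ref{obst}) weakly. It is {\em global} if $\Omega=\R^n$. We set $K(u)=\{u=0\}$ and $\Gamma(u)=\Omega\cap\partial\{u>0\}$. The equation is invariant under isometries and under the scaling
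$$u_{y,r}(x)=r^{-p'}u(y+rx).$$
For each unit vector $e$ we have the global solutions
$$H_e(x)=\frac1{p'}\max(x\cdot e,0)^{p'},\qquad S_e(x)=\frac1{p'}|x\cdot e|^{p'}.$$
The radial solution $2^{-q}|x|^{p'}/p'$ in the plane has $V=x/2$.

Bounded solutions satisfy interior $C^{1,\alpha}$-estimates (\cite{dib}, \cite{tolk}), and they are analytic where the gradient does not vanish. If $B_{2r}(y)\subset\Omega$, then Harnack's inequality \cite{serrin} and the non-degeneracy estimate in \cite{KKPS} give
\begin{equation}\label{growth}
\sup_{B_r(y)}u\le C(u(y)+r^{p'}),\qquad
\sup_{B_r(y)}u\ge c\,r^{p'}\ \hbox{ if }y\in\overline{\{u>0\}},
\end{equation}
with positive constants depending only on $n$ and $p$.

\begin{lemma}\label{compact}
Let $u_j$ be solutions in $B_{R_j}$, where $R_j\to\infty$ and $u_j(0)$ is bounded. Then a subsequence converges in $C^1_{\rm loc}(\R^n)$ to a global solution $v$. Along it, limits of points of $\Gamma(u_j)$ belong to $\Gamma(v)$, and on each compact subset of the interior of $K(v)$ we have $u_j=0$ for large $j$.
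\end{lemma}
\begin{proof}
Everything except the equation for $v$ follows directly from (\ref{growth}) and the $C^{1,\alpha}$-estimate. The function $\Delta_pv$ is bounded, equals $1$ in $\{v>0\}$ and vanishes in the interior of $K(v)$. Since $v$ inherits (\ref{growth}), each ball centered on $\Gamma(v)$ contains a ball of comparable radius in which $v>0$. Hence $\Gamma(v)$ has measure zero.
\end{proof}

Convergence of solutions will always be meant in $C^1_{\rm loc}$. A {\em blow-up limit} at $y\in\Gamma(u)$ is a limit of $u_{y,r_j}$ with $r_j\to0$. We call $y$ {\em regular} if some blow-up limit at $y$ is of the form $H_e$, and {\em singular} otherwise.

\begin{lemma}[Comparison principle]\label{comp}
Let $u,v$ be solutions in a neighborhood of $\overline D$, where $D$ is open and bounded. If $u\le v$ on $\partial D$, then $u\le v$ in $D$.
\end{lemma}
\begin{proof}
Test both equations with $(u-v-\epsilon)^+\chi_D$. Then use the strict monotonicity of $A$ and the fact that $\chi_{\{u>0\}}\ge\chi_{\{v>0\}}$ where $u>v$.
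\end{proof}

\begin{lemma}\label{tangent}
Let $n=2$, let $u,v$ be solutions near $y$, and suppose that $\nabla u(y)=\nabla v(y)\ne0$. Then either $V_u=V_v$ near $y$, or $y$ is an isolated zero of $V_u-V_v$ with negative index.
\end{lemma}
\begin{proof}
Near $y$ we have $V_u-V_v=M\nabla(u-v)$, where $M=\int_0^1DA(\nabla v+t\nabla(u-v))\,dt$ is analytic, symmetric and positive definite. This field is divergence free. If $u-v$ is not constant, its first non-constant Taylor term $T$ has degree $d\ge2$ and satisfies $\Div(M(y)\nabla T)=0$. So $T$ is harmonic after a linear change of variables, and the index is $1-d$.
\end{proof}

Finally we state two known results for later use.

\begin{theorem}[Whitney \cite{whitney}]\label{whit}
Let $E\subset\R$ be compact and $f:E\to\R$. Suppose that at each accumulation point $a$ of $E$ the quotient $(f(s)-f(t))/(s-t)$ has a finite limit as $s,t\to a$ in $E$, $s\ne t$. Then $f$ has an extension in $C^1(\R)$.
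\end{theorem}

\begin{theorem}\label{linear}
Let $a>0$, and let $M$ be a bounded, symmetric, uniformly positive matrix field in $B_1^+=B_1\cap\{x_2>0\}\subset\R^2$. Suppose that $\varphi\in H^1(B_1^+,x_2^a\,dx)$ satisfies
$$\int_{B_1^+}x_2^a\,M\nabla\varphi\cdot\nabla\zeta=0\qquad\hbox{for all }\zeta\in C_0^\infty(B_1).$$
{\rm 1)} There are $\alpha>0$ and $C$, depending only on $a$ and the bounds for $M$, such that $\|\varphi\|_{C^{0,\alpha}(B^+_{1/2})}\le C\sup|\varphi|$.\\
{\rm 2)} If $M\in C^{l,\alpha}(\overline{B_1^+})$, where $l\ge0$ and $0<\alpha<1$, then $\varphi\in C^{l+1,\alpha}(\overline{B^+_{1/2}})$.
\end{theorem}
Part 1) is the De Giorgi--Nash--Moser estimate for a doubling measure which supports a Poincar\'e inequality (see \cite{sturm}). For part 2) see \cite[Theorem 1.1]{TTV}.

\section{Classification of Global Solutions and Blow-up Limits}

To a solution $v$ we associate the function $w=(p'v)^{1/p'}$. Then
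\begin{equation}\label{weq}
V_v=wA(\nabla w)\qquad\hbox{and}\qquad w\,\Delta_pw=1-|\nabla w|^p\qquad\hbox{in }\{w>0\}.
\end{equation}

\begin{lemma}\label{grad}
If $v$ is a global solution, then $w$ is $1$-Lipschitz. If $w(y)>0$ and $\nabla w(y)=e$ is a unit vector, then $w=x\cdot e-t$ in $\{x\cdot e>t\}$, where $t=y\cdot e-w(y)$.
\end{lemma}
\begin{proof}
Where $w>0$ and $\nabla w\ne0$, differentiation of (\ref{weq}) gives
\begin{equation}\label{diff}
{\mathcal L}\,\partial_ew=\frac{|\nabla w|^p-1}{w^2}\,\partial_ew,\qquad
{\mathcal L}\varphi:=\Div(DA(\nabla w)\nabla\varphi)+\frac pwA(\nabla w)\cdot\nabla\varphi .
\end{equation}
Let $L$ be the supremum of $|\nabla w(y)|$ over all global solutions and all $y$ with $w(y)>0$. By scaling it suffices to consider $y=0$ and $w(0)=1$. By Lemma \ref{compact}, $L$ is finite and attained, say $\nabla w(0)=Le$ with $|e|=1$. Then $\partial_ew$ has a maximum at $0$, and (\ref{diff}) shows that $L\le1$.

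Now let $|e|=1$ and $\varphi=1-\partial_ew\ge0$. Near a zero of $\varphi$ in $\{w>0\}$ we have $0\le 1-|\nabla w|^p\le p\varphi$, so that ${\mathcal L}\varphi\le C\varphi$. By the strong maximum principle, $\{\varphi=0\}$ is open and closed in $\{w>0\}$. Hence $\nabla w(y)=e$ implies $w=x\cdot e-t$ in the component of $\{w>0\}$ which contains $y$. The boundary of that component lies in $\{x\cdot e=t\}$, so the component is the half-space $\{x\cdot e>t\}$.
\end{proof}

From here to the end of Section \ref{sec-smooth} we assume that $n=2$.

\begin{theorem}\label{global}
Let $v$ be a global solution with $0\in\Gamma(v)$. Then $K(v)$ is convex. Moreover:\\
{\rm 1)} If $K(v)$ contains a segment of the line $\{x\cdot e=0\}$ whose midpoint lies in the closure of $\{v>0\}\cap\{x\cdot e>0\}$, then $v=H_e$ in $\{x\cdot e>0\}$.\\
{\rm 2)} If $K(v)$ has empty interior, then $K(v)=\{0\}$ or $v=S_e$ for some $e$.\\
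{\rm 3)} If $K(v)$ has interior points, then each blow-up limit of $v$ at $0$ is of the form $H_e$.
\end{theorem}
\begin{proof}
Take two points of $K(v)$, and choose coordinates in which they are $(\pm d,0)$. Let $h=S_{e_2}$. By Lemma \ref{grad}, $w\le|x_2|$, that is $v\le h$, on the lines $x_1=\pm d$. In the strip between them, $w\le d+|x_2|$ and $|\nabla v|\le(d+|x_2|)^q$. The function $\varphi=(v-h)^+\chi_{\{|x_1|<d\}}$ is therefore locally Lipschitz, and
$$E(t):=\int_{\{|x_2|<t\}}(V_v-V_h)\cdot\nabla\varphi$$
is non-negative, non-decreasing and of polynomial growth. For $t\ge1$ let $Q_t=\{|x_1|<d,\ t<|x_2|<t+1\}$. In $Q_t$ the sum $|\nabla v|+|\nabla h|$ is comparable to $t^q$. Thus, in $Q_t\cap\{\varphi>0\}$,
$$|V_v-V_h|\le Ct^{1-q}|\nabla\varphi|,\qquad (V_v-V_h)\cdot\nabla\varphi\ge c\,t^{1-q}|\nabla\varphi|^2 ,$$
with constants independent of $t$. We have $\Delta_pv=\Delta_ph=1$ in $\{\varphi>0\}$. Testing with $\varphi$ times a cut-off function of $x_2$, and using Poincar\'e's inequality in $x_1$, we find
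$$E(t)\le\int_{Q_t}|V_v-V_h|\,\varphi\le Ct^{1-q}\int_{Q_t}|\nabla\varphi|^2\le C\,(E(t+1)-E(t)).$$
So $E$ would grow exponentially unless it vanishes. Hence $\varphi=0$, and $v=0$ on $[-d,d]\times\{0\}$. This proves convexity.

1) After a change of coordinates and scale, $e=e_2$ and the segment is $[-2,2]\times\{0\}$. Then $w\le x_2$ for $|x_1|<2$, $x_2>0$. If equality holds at one such point, then $\nabla w=e_2$ there, and Lemma \ref{grad} gives the claim. Suppose that the inequality is strict.

Let $v_R$ be the radial solution with contact set $\overline{B_R(-Re_2)}$. At distance $s$ from this disk,
$$|V_{v_R}|=s\,\frac{2R+s}{2R+2s}\ge s\Big(1-\frac s{2R}\Big),$$
and integration gives $w_R\ge s-s^2/(2R)$. On the upper unit half-circle we have $s=x_2+x_1^2/(2R)+O(R^{-2})$, and so
$$w_R\ge x_2+\frac{x_1^2-x_2^2}{2R}-O(R^{-2}).$$
For large $R$ the right-hand side exceeds $x_2$ where $x_2\le1/2$, and it exceeds $w$ where $x_2\ge1/2$. Thus $v<v_R$ on the closed half-circle. The same is then true for $v_R(\cdot-\epsilon e_2)$ with a small $\epsilon>0$. Since $v=0$ on the diameter, Lemma \ref{comp} gives $v\le v_R(\cdot-\epsilon e_2)$ in $B_1^+$. So $v=0$ in $B_1^+$ near the origin, contrary to the assumption.

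2) If $K(v)\ne\{0\}$, then $K(v)$ is contained in a line through $0$ and contains a segment. Apply 1) on both sides.

3) Let $v_0$ be a blow-up limit, and let $\mathcal C$ be the closed tangent cone of $K(v)$ at $0$. Then ${\mathcal C}\subset K(v_0)$, and by Lemma \ref{compact} the interior of $K(v_0)$ lies in $\mathcal C$. As $K(v_0)$ is convex and $0\in\Gamma(v_0)$, the set $K(v_0)=\mathcal C$ is a sector with opening in $(0,\pi]$. Let $e,e'$ be the outer normals of its two sides. By 1), $v_0=H_e$ in $\{x\cdot e>0\}$ and $v_0=H_{e'}$ in $\{x\cdot e'>0\}$. These half-planes overlap because the opening is positive. Hence $e=e'$ and $v_0=H_e$.
\end{proof}

The theorem gives no information when $K(v)=\{0\}$. To treat this case we identify $\R^2$ with $\C$, write $x=re^{i\theta}$, and consider the scale invariant complex quotient
$$Z_u(x)=\frac{V_u(x)}{x}\qquad(x\ne0).$$
If $u=r^{p'}g(\theta)$, then $Z_u=Z(\theta)=\xi+i\eta$, where
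\begin{equation}\label{gZ}
(p'g,\,g')=|Z|^{q-1}(\xi,\eta).
\end{equation}
The equation $\Div V_u=1$ reads $2\xi+\eta'=1$, and the compatibility condition in (\ref{gZ}) is $(|Z|^{q-1}\xi)'=p'|Z|^{q-1}\eta$. For $Z\ne0$ these two equations are equivalent to
\begin{equation}\label{ode}
\xi'=\Big(2+(p-2)\frac PN\Big)\eta,\qquad \eta'=1-2\xi,
\end{equation}
where $P=\xi-|Z|^2$ and $N=\xi^2+(p-1)\eta^2$. Conversely, a solution of (\ref{ode}) with $\xi>0$ defines through (\ref{gZ}) a positive homogeneous solution of (\ref{obst}) in a sector. Let
$$\D=\{P>0\}=\{|Z-\tfrac12|<\tfrac12\}.$$

\begin{lemma}\label{phase}
The set $\D\setminus\{\frac12\}$ is a union of closed orbits of {\rm(\ref{ode})}. Each is symmetric in the real axis and meets it exactly twice, once on each side of $\frac12$.
\end{lemma}
\begin{proof}
The only equilibrium is $\frac12$. The linearization there is $\xi'=p\eta$, $\eta'=1-2\xi$, so near $\frac12$ the orbits rotate about it with angular speed bounded away from zero. Along every orbit,
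\begin{equation}\label{Peq}
P'=(p-2)\,\frac{\eta\eta'}N\,P .
\end{equation}
Consider a maximal arc of an orbit in $\D\cap\{\eta>0\}$. On the line $\xi=\frac12$ we have $\xi'=p|Z|^2\eta/N>0$, so $\eta'$ changes sign at most once. Also $|Z|^{q-1}\xi$ is increasing along the arc. The map $Z\mapsto(|Z|^{q-1}\xi,\eta)$ is continuous and injective on $\overline\D$. Hence the arc has a limit at each end. By the rotation just noted, this limit is not $\frac12$.

Suppose that it is $0$. Near $0$ we can use $\eta$ as parameter, and (\ref{Peq}) gives
$$\frac{d\log P}{d\eta}=(p-2)\frac\eta N\le\frac\gamma\eta,\qquad \gamma:=\frac{\max(p-2,0)}{p-1}<1 .$$
Hence $\xi\ge P\ge c\eta^\gamma$ for small $\eta$. It follows that $|d\log P/d\eta|\le C\eta^{1-2\gamma}$, which is integrable at $0$. This contradicts $P\to0$.

So both limits are regular points of (\ref{ode}) and are reached in finite time. By (\ref{Peq}) they lie in $\D$, and hence on the real axis. By the sign of $\eta'$ they lie on different sides of $\frac12$. The symmetry $(\theta,\eta)\mapsto(-\theta,-\eta)$ completes the proof.
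\end{proof}

We define $I:\C\to[0,1]$ as follows. For $0<t<1$ let $I=t$ on the orbit through $(1+t)/2$. Let $I(\frac12)=0$, and let $I=1$ outside $\D$. The orbits are nested Jordan curves which fill $\D\setminus\{\frac12\}$, so $I$ is continuous. They cross the real axis transversally, so $I$ is smooth with $\nabla I\ne0$ in $\D\setminus\{\frac12\}$.

We say that $g\in C^1(\R)$ is a {\em profile of order} $k\in\{1,2,\dots\}$ if $g$ is even and $2\pi/k$-periodic, and $g'<0$ in $(0,\pi/k)$. By (\ref{gZ}) and Lemma \ref{phase}, an orbit of least period $2\pi/k$ yields a positive profile of order $k$. The solution $S_{e_1}$ has the profile $|\cos\theta|^{p'}/p'$, of order $2$.

\begin{remark}\label{new}
As $I\to0$ the period tends to $2\pi/\sqrt{2p}$. As $I\to1$ it tends to $\pi$, because $\partial\D\setminus\{0\}$ is an orbit with angular speed $2$, and the time spent in $\{|Z|<\delta\}$ is $O(\delta)$. So positive homogeneous solutions of order $k$ exist for every integer $k$ with $3\le k<\sqrt{2p}$.
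\end{remark}

\begin{theorem}\label{homog}
Let $u$ be a solution in $B_1$, and let $0$ be a singular point. Then there is a global solution $h=r^{p'}g(\theta)$ such that every blow-up limit at $0$ is a rotation of $h$. Here $g$ is a positive constant, or $g$ is a positive profile, or $h=S_{e_1}$.
\end{theorem}
\begin{proof}
We may assume that $u$ is not the radial solution.

{\em Step 1: $Z_u\ne\frac12$ in a punctured neighborhood of $0$.} For $z\in B_1$ let
$$Y_z=V_u-\tfrac12(x-z).$$
Apply Lemma \ref{tangent} to $u$ and the radial solution centered at $z$. Since $B_1\setminus\{z\}$ is connected, either $Y_z\equiv0$, or all zeros of $Y_z$ in $B_1\setminus\{z\}$ are isolated and have negative index. For $z=0$ the second case holds.

Let $d(r)$ be the winding number of $Y_0$ on a circle $\partial B_r$ free of zeros. As $u$ is not constant near $0$, there is $z\in B_r$ with $V_u(z)\ne0$ and $|z|<\min_{\partial B_r}|Y_0|$. Then $Y_z$ has winding number $d(r)$ on $\partial B_r$, and $Y_z(z)\ne0$. Hence $d(r)\le0$. For two such circles, the number of zeros of $Y_0$ in $B_R\setminus B_r$ is at most $d(r)-d(R)\le-d(R)$. Letting $r\to0$ we see that $Y_0$ has finitely many zeros in $B_R$.

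{\em Step 2: a minimum principle.} Let $v$ be any solution near $y\ne0$, and suppose that $I(Z_v)$ has a local minimum at $y$ with value in $(0,1)$. We claim that, near $y$, $Z_v$ depends only on $\theta$ and solves (\ref{ode}). In particular $I(Z_v)$ is then constant near $y$.

Let $h$ be the homogeneous solution, in a sector around $y$, with $Z_h(y)=Z_v(y)$. If the claim fails, then by Lemma \ref{tangent} the function $Z_v-Z_h$ has an isolated zero of non-zero index at $y$. So there are points $y_j\to y$ at which $Z_v-Z_h$ is a positive multiple of $-\nabla I(Z_v(y))$. For large $j$ we get
$$I(Z_v(y_j))<I(Z_h(y_j))=I(Z_v(y)),$$
a contradiction.

{\em Step 3: $m(r):=\min_{\partial B_r}I(Z_u)$ has a limit $m_0$ as $r\to0$.} If not, there are arbitrarily small closed annuli centered at $0$ on which the minimum $t$ of $I(Z_u)$ is not attained on the boundary. Then $t<1$, and $t>0$ by Step 1. By Step 2 the set where this minimum is attained is both open and closed in the annulus, which is impossible.

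{\em Step 4.} Let $v$ be a blow-up limit. Then $\min_{\partial B_r}I(Z_v)=m_0$ for every $r>0$.

If $m_0=0$, then $V_v-x/2$ has a zero on every circle. By Lemma \ref{tangent} and connectedness it vanishes identically, and $v$ is the radial solution.

If $0<m_0<1$, then Step 2 and connectedness show that $Z_v$ is a $2\pi$-periodic solution of (\ref{ode}) on the orbit $\{I=m_0\}$. As $v(0)=0$, the function $v$ is a rotation of $r^{p'}g(\theta)$, where $g$ is the profile of that orbit.

Let finally $m_0=1$. By (\ref{growth}), the function $v-|x|^{p'+1}$ attains a positive maximum at some $y\ne0$. There $Z_v(y)$ is real and positive. It does not lie in $\D$, so $Z_v(y)\ge1$. By (\ref{weq}) and Lemma \ref{grad},
$$|y|\le|V_v(y)|=w(y)|\nabla w(y)|^{p-1}\le w(y)\le|y| .$$
Thus $|\nabla w(y)|=1$, and by Lemma \ref{grad} the set $K(v)$ contains a line. Blow-up limits of $v$ at $0$ are blow-up limits of $u$, and $0$ is singular for $u$. So parts 3) and 2) of Theorem \ref{global} give $v=S_e$ for some $e$.
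\end{proof}

\section{Regularity of the free boundary and uniqueness of blow-up limits}

We can now state our main result.

\begin{theorem}\label{main}
Let $n=2$ and $1<p<\infty$, let $u$ be a solution of {\rm(\ref{obst})} in $\Omega$, and let $y\in\Gamma(u)$. Then $u_{y,r}$ converges in $C^1_{\rm loc}(\R^2)$ as $r\to0$. The limit $h$ is homogeneous of degree $p'$, and one of the following holds:\\
{\rm 1)} $h=H_e$. Near $y$ the free boundary is a $C^1$-graph consisting of regular points, and $K(u)$ is the region on one side of it.\\
{\rm 2)} $h=S_e$.\\
{\rm 3)} $h>0$ in $\R^2\setminus\{0\}$, and $y$ is an isolated point of $K(u)$.\\
In cases {\rm 2)} and {\rm 3)} the set $K(u)$ has density zero at $y$. These points form a relatively closed subset of $\Omega$ which is locally contained in a $C^1$-curve.
\end{theorem}

What remains to be excluded is a rotation of the rescaled solutions. This is done by the following form of the Aleksandrov reflection. The case of a single point is the argument of \cite[Proposition 4.2]{SW}.

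\begin{proposition}\label{reflect}
Let $u$ be a solution in a neighborhood of $\overline{B_1}$, and let
$$\phi(x_1,x_2)=u(x_1,x_2)-u(x_1,-x_2).$$
Suppose that $1>t_1>\dots>t_l>-1$, where $l\ge1$, and that the numbers $\partial_2u(t_j,0)$ are non-zero and alternate in sign. Then there are $0<\theta_1<\dots<\theta_l<\pi$ such that $\phi(e^{i\theta_j})\,\partial_2u(t_j,0)>0$ for each $j$.
\end{proposition}
\begin{proof}
Let $s_j$ be the sign of $\partial_2u(t_j,0)$. On the diameter we have $\phi=0$ and $\partial_2\phi=2\partial_2u$. So a short open vertical segment above $(t_j,0)$ lies in a component $D_j$ of $B_1^+\cap\{s_j\phi>0\}$. The mirror image of $u$ is a solution, so by Lemma \ref{comp} the function $\phi$ cannot vanish on all of $\partial D_j$. Hence $\partial D_j$ contains a point $e^{i\theta_j}$, $0<\theta_j<\pi$, at which $s_j\phi>0$. All points of $B_1^+$ near it belong to $D_j$.

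We can therefore join $(t_j,0)$ to $e^{i\theta_j}$ by a simple arc whose interior lies in $D_j$. Consecutive arcs are disjoint, because $\phi$ has opposite signs on them. The Jordan curve theorem gives $\theta_j<\theta_{j+1}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
{\em Step 1: monotonicity near $H_e$.} Let solutions $u_j$ converge to $H_e$, and let $\nu\ne e$ be a unit vector with $\nu\cdot e>0$. We claim that there is $\epsilon>0$ such that $\partial_\nu u_j\ge0$ in $B_\epsilon$ for large $j$.

If not, we pass to a subsequence and translate by vectors tending to $0$ to achieve $\partial_\nu u_j(0)<0$. We rotate so that $\nu=e_2$. Let $\phi_j$ be as in Proposition \ref{reflect}. Consider a point $x$ of the closed upper unit half-circle and its mirror image $\bar x$. There are three cases.
\begin{itemize}
\item If $\bar x\cdot e<0$, then $u_j=0$ near $\bar x$ by Lemma \ref{compact}.
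\item If $\bar x\cdot e\ge0$ and $x_2>0$, then $H_e(x)>H_e(\bar x)$.
\item If $\bar x\cdot e\ge0$ and $x_2=0$, then $x\cdot e>0$ because $e\ne e_2$. So $\partial_2H_e(x)>0$.
\end{itemize}
In each case $\phi_j\ge0$ in a fixed relative neighborhood of $x$ for large $j$. Hence $\phi_j\ge0$ on the whole half-circle for large $j$. This contradicts Proposition \ref{reflect} with $l=1$.

Suppose in addition that $0\in\Gamma(u_j)$. Fix a small $\delta>0$ and apply the claim to the two directions with $\nu\cdot e=\sin\delta$. For large $j$, the function $u_j$ is then non-decreasing near $0$ in all directions between them. Consequently $K(u_j)$ is near $0$ the subgraph, in the direction $e$, of a function with Lipschitz constant at most $\tan\delta$. At each point of this graph, the contact set of any blow-up limit has interior points. By Theorem \ref{global} 3) and a diagonal argument, all these points are regular.

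{\em Step 2: regular points.} Let $u_{y,r_j}\to H_e$. By Step 1, $\Gamma(u)$ is near $y$ a Lipschitz graph consisting of regular points. As $\delta$ is arbitrary, the direction of a secant tends to $e^\perp$ when both of its endpoints tend to $y$. The same reasoning applies at each point of the graph, so the graph is of class $C^1$. Every blow-up limit at $y$ vanishes in $\{x\cdot e\le0\}$, and so it equals $H_e$ by Theorem \ref{global} 1).

{\em Step 3: uniqueness at singular points.} Let $y=0$ be singular, and let $g$ be given by Theorem \ref{homog}. We may assume that $g$ is a profile of order $k$. Write $h_\gamma=r^{p'}g(\theta-\gamma)$. If there are two different blow-up limits, then in suitable coordinates they are $h_\gamma$ and $h_{-\gamma}$ with $0<\gamma\le\pi/(2k)$.

The profile $g$ is a strictly increasing function of $\cos k\theta$. Therefore
$$h_\gamma(e^{i\theta})-h_\gamma(e^{-i\theta})=g(\theta-\gamma)-g(\theta+\gamma)$$
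has the sign of $\sin k\theta$. Its zeros are simple, the derivative there being $-2g'(\gamma)$ or $2g'(\pi/k-\gamma)$. As $\phi$ always vanishes at $(\pm1,0)$, we obtain:
\begin{itemize}
\item[$(*)$] For any solution sufficiently close to $h_\gamma$ in $C^1(\overline{B_1})$, the function $\phi(e^{i\theta})$ is positive for small $\theta>0$ and has exactly $k-1$ zeros in $(0,\pi)$, all of them simple.
\end{itemize}
After one rescaling, $(*)$ applies to $u$. On the other hand, the numbers $\partial_2h_{\pm\gamma}(1,0)=\mp g'(\gamma)$ have opposite signs. So $\partial_2u(t,0)$ changes sign infinitely often as $t\downarrow0$. This contradicts Proposition \ref{reflect} with $l=k+1$.

Thus $u_{0,r}$ converges. The limit is positive almost everywhere, so $K(u)$ has density zero at $0$. If the limit is positive on $\partial B_1$, then $u>0$ in a punctured neighborhood of $0$.

{\em Step 4: for $S_e$ even a single turn is impossible.} Suppose that $u_j\to S_e$ and $(u_j)_{0,\rho_j}\to S_{e'}$, where $0<\rho_j<1$. We claim that $e'=\pm e$.

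Otherwise we may take $S_e=h_\gamma$ and $S_{e'}=h_{-\gamma}$ as in Step 3, with $k=2$. For large $j$ we have $\partial_2u_j(\rho_j,0)<0<\partial_2u_j(-\rho_j,0)$. Proposition \ref{reflect} gives $\theta_1<\theta_2$ with $\phi_j(e^{i\theta_1})<0<\phi_j(e^{i\theta_2})$, which contradicts $(*)$.

{\em Step 5: the singular set.} By Step 2 the set $\Sigma$ of singular points is relatively closed. Let $0$ be a point of $\Sigma$ which is not isolated in $\Sigma$. Then $u_{0,r}\to S_e$ for some $e$. Take $y_j\ne z_j$ in $\Sigma$, both tending to $0$, and let $s_j=|z_j-y_j|$. Along a subsequence, $(z_j-y_j)/s_j\to\zeta$ and $u_{y_j,s_j}\to v$, where $0\in\Gamma(v)$ and $v(\zeta)=0$.

Suppose that $K(v)$ has interior points. By Theorem \ref{global} 3), suitable rescalings of $u$ centered at $y_j$ then converge to some $H_{e''}$. By Step 1, $y_j$ is regular for large $j$, a contradiction. So Theorem \ref{global} 2) gives $v=S_{e'}$ with $e'\cdot\zeta=0$.

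For $R_j=(|y_j|+s_j)^{1/2}$ we have $u_{y_j,R_j}\to S_e$, and $s_j<R_j$. Step 4 shows that $e'=\pm e$. Thus the direction of a secant of $\Sigma$ tends to $e^\perp$ when both endpoints tend to $0$. For small $\delta$, the set $\Sigma\cap\overline{B_\delta}$ is therefore a Lipschitz graph over a compact subset of the line $e^\perp$. The same argument shows that the secants converge at each of its accumulation points, and Theorem \ref{whit} completes the proof.
\end{proof}

\section{Smoothness of the regular part}\label{sec-smooth}

\begin{theorem}\label{smooth}
In case {\rm 1)} of Theorem \ref{main}, the free boundary is a $C^\infty$-curve near $y$, and $u^{1/p'}$ is of class $C^\infty$ in $\overline{\{u>0\}}$ near $y$.
\end{theorem}
\begin{proof}
Let $y=0$, $e=e_2$ and $w=(p'u)^{1/p'}$. Let points $x_j\in\{u>0\}$ converge to a free boundary point $z$ near $0$, and let $\nu$ be the unit normal at $z$ pointing into $\{u>0\}$. Rescale $u$ about a nearest free boundary point to $x_j$, by its distance to $x_j$. Since $\Gamma(u)$ is $C^1$, each limit vanishes in $\{x\cdot\nu\le0\}$. So it equals $H_\nu$ by Theorem \ref{global} 1), and $\nabla w(x_j)\to\nu$. Thus $w$ is $C^1$ up to the free boundary.

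We use the partial hodograph transform (cf. \cite{KN}), defined by $w(x_1,\psi(x_1,t))=t$ for $t\ge0$. The function $\psi$ is $C^1$ up to $t=0$ and smooth for $t>0$, and $\nabla\psi(0)=(0,1)$. The energy becomes $\int t^{p'}F(\nabla\psi)\,dx_1dt$, where
$$F(a,b)=\frac1p(1+a^2)^{p/2}\,b^{1-p}+\frac b{p'},\qquad D^2F(0,1)=\begin{pmatrix}1&0\\0&p-1\end{pmatrix}.$$
Hence $\Div(t^{p'}DF(\nabla\psi))=0$ in a small half-disk, in which $D^2F$ is uniformly positive on the convex hull of the values of $\nabla\psi$. As $DF(\nabla\psi)$ is bounded, the weak form of this equation holds also for test functions that do not vanish at $t=0$.

We apply Caccioppoli's inequality and Theorem \ref{linear} 1) to the difference quotients of $\psi$ in $x_1$, which are uniformly bounded. It follows that $\psi_1=\partial_1\psi$ lies in $C^{0,\alpha}$ for some $\alpha\in(0,1)$. It also follows that $\psi_1$ solves the equation in Theorem \ref{linear}, with weight $t^{p'}$ and $M=D^2F(\nabla\psi)$. Interior estimates in disks of radius $t/2$ give $|\nabla\psi_1|\le Ct^{\alpha-1}$.

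Put $f=-\partial_1(F_a(\nabla\psi))$. Integrating the equation in $t$ and differentiating again we get
\begin{equation}\label{normal}
F_{ab}(\nabla\psi)\,\psi_{1t}+F_{bb}(\nabla\psi)\,\psi_{tt}=f(x_1,t)-p'\int_0^1s^{p'}f(x_1,st)\,ds .
\end{equation}
The function $f$ involves only $\nabla\psi$ and $\nabla\psi_1$. So $|D^2\psi|\le Ct^{\alpha-1}$, and $\nabla\psi\in C^{0,\alpha}$ up to $t=0$.

Now suppose that $\nabla\psi\in C^{l,\alpha}$ locally up to $t=0$. Then $\nabla\psi_1\in C^{l,\alpha}$ by Theorem \ref{linear} 2), and $\psi_{tt}\in C^{l,\alpha}$ by (\ref{normal}). Hence $\nabla\psi\in C^{l+1,\alpha}$. By induction $\psi$ is smooth up to $t=0$, which proves both assertions.
\end{proof}

\section{A singular free boundary in four dimensions}

In this section $n=4$ and $1<p<2$, so that $q>1$. We look for an axially symmetric homogeneous solution by shooting from a conical free boundary. The example was suggested by the cone that O. Savin and H. Yu \cite{SY} found for the Alt--Phillips problem with exponent close to that of the obstacle problem.

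Write $x=(x',z)\in\R^3\times\R$, $\rho=|x'|=r\sin\theta$ and $z=r\cos\theta$. For $u=r^{p'}g(\theta)$ let
\begin{equation}\label{polar}
(p'g,\,g')=m^q(\cos\psi,\sin\psi),\qquad \kappa=\frac m{\sin\theta},\qquad\beta=\theta+\psi-\frac\pi2 .
\end{equation}
Then $V_u=rm(\cos\psi\,e_r+\sin\psi\,e_\theta)$ and
\begin{equation}\label{uz}
\partial_zu=-(rm)^q\sin\beta .
\end{equation}
The equation $\Div V_u=1$ and the compatibility condition in (\ref{polar}) read
$$m'\sin\psi+m(1+\beta')\cos\psi=\lambda:=1-2\kappa\cos\beta,$$
$$m'\cos\psi=m(1+(p-1)\beta')\sin\psi .$$
Solving for the derivatives gives
\begin{equation}\label{mbeta}
m\beta'=\mu:=\frac{\lambda\cos\psi-\kappa\sin\theta}{\cos^2\psi+(p-1)\sin^2\psi},\qquad
m'=(\lambda+(p-2)\mu\cos\psi)\sin\psi .
\end{equation}
With a new time $\tau$ given by $d\theta=m\,d\tau$ we obtain
\begin{equation}\label{system}
\dot\theta=\kappa\sin\theta,\qquad\dot\beta=\mu,\qquad
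\dot\kappa=\kappa\big[(\lambda+(p-2)\mu\cos\psi)\sin\psi-\kappa\cos\theta\big].
\end{equation}
This is a smooth autonomous system for $(\theta,\beta,\kappa)\in\R^3$.

For $0\le\alpha\le\pi/2$ the point $(\alpha,\alpha,0)$ is an equilibrium with eigenvalues $1$, $0$ and $-q$. The eigenvector for $1$ is transversal to the invariant plane $\{\kappa=0\}$. Let $O_\alpha$ be the branch in $\{\kappa>0\}$ of the one-dimensional unstable manifold. By the unstable manifold theorem with parameters (see \cite{HPS}), its initial arcs depend continuously on $\alpha$.

Let $0<\alpha<\pi/2$, and follow $O_\alpha$ as long as it stays in
$$U=\{\theta<\pi/2,\ \beta>0\}.$$
It defines a function $u_\alpha=r^{p'}g_\alpha(\theta)$ for $\theta>\alpha$, with $\Delta_pu_\alpha=1$ and $g_\alpha(\alpha+)=g_\alpha'(\alpha+)=0$. In $U$ we have $\psi>0$, and $\psi\to\pi/2$ as $\tau\to-\infty$. As long as $\psi<\pi$, the function $g_\alpha$ is increasing and hence positive, which forces $\psi<\pi/2$. So $g_\alpha$ is positive and increasing throughout. Consequently $m^q\ge p'g_\alpha$ stays away from zero after any given time. By (\ref{mbeta}) we have $|m'|\le C_\alpha(1+m)$, so $m$ is also bounded. Thus $O_\alpha$ reaches $\partial U$ in finite time.

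Let $\mathcal A$ be the set of $\alpha\in(0,\pi/2)$ for which the first point on $\partial U$ has $\beta=0$ and $\theta<\pi/2$. Let $\mathcal B$ be the set for which it has $\beta>0$ and $\theta=\pi/2$.

{\em Both sets are open.} The function $\varphi=-\partial_zu_\alpha$ is homogeneous of degree $q$ and satisfies
\begin{equation}\label{jacobi}
\Div(DA(\nabla u_\alpha)\nabla\varphi)=0 .
\end{equation}
Where $m>0$ this is a regular linear equation of second order for the angular part of $\varphi$, whose zeros are therefore simple. By (\ref{uz}), $O_\alpha$ meets $\{\beta=0\}$ transversally. It meets $\{\theta=\pi/2\}$ transversally because $\dot\theta>0$.

{\em The set $\mathcal B$ is not empty.} On an initial arc of $O_{\pi/2}$ we have $\beta>\pi/4$ and $\theta>\pi/2$. By continuity, each $\alpha<\pi/2$ close to $\pi/2$ belongs to $\mathcal B$.

{\em The set $\mathcal A$ is not empty.} On $O_0$ we have $\theta=\beta=0$ and $\dot\kappa=\kappa(1-3\kappa)$. So $O_0$ converges to the equilibrium $(0,0,\frac13)$, which is hyperbolic with eigenvalues $\frac13$, $-\frac q3$ and $-1$. Its stable manifold lies in $\{\theta=0\}$. Its unstable manifold lies on the line $\beta=0$, $\kappa=\frac13$, which corresponds to the cylindrical solution $u_0=3^{-q}\rho^{p'}/p'$. As $\alpha\downarrow0$, the orbits $O_\alpha$ pass arbitrarily close to this equilibrium, with $\theta>0$. By the Hartman--Grobman theorem and continuous dependence they then follow the unstable manifold. Hence $g_\alpha$ converges to the angular part of $u_0$, smoothly on compact subsets of $(0,\pi/2)$.

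Suppose that $\mathcal A$ is empty. Then $-\partial_zu_\alpha>0$ for $\alpha<\theta<\pi/2$. We normalize the Cauchy data of its angular part at $\theta=\pi/4$ to have length one, and let $\alpha\to0$ in (\ref{jacobi}). A subsequence converges to a non-trivial non-negative, hence positive, solution of
$$\varphi_{\rho\rho}+\frac{3-q}\rho\,\varphi_\rho+q\,\varphi_{zz}=0\qquad\hbox{in }\{\rho>0,\ z>0\},$$
homogeneous of degree $q$. We stretch $z$ to remove the factor $q$, and write $\rho^{(3-q)/2}\varphi=r^\ell f(\theta)$ in the new polar coordinates. Then $f>0$ and
$$f''+\ell^2f=\frac{s(s-1)}{\sin^2\theta}\,f\quad\hbox{in }(0,\pi/2),\qquad
\ell=\frac{3+q}2,\quad s=\frac{1+|2-q|}2 .$$
The function $f_0=\sin^s\theta\cos\theta$ solves the same equation with $s+1$ in place of $\ell$. We have $\ell>s+1$ precisely because $q>1$. So $f/f_0$ satisfies
$$\big(f_0^2\,(f/f_0)'\big)'=-\big(\ell^2-(s+1)^2\big)f_0f<0 .$$
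It is therefore a positive and strictly concave function of the variable $\int_{\pi/4}^\theta f_0^{-2}$. Since $s\ge1/2$, this variable ranges over all of $\R$, and we have a contradiction.

The interval $(0,\pi/2)$ is connected, so some $\alpha$ belongs to neither $\mathcal A$ nor $\mathcal B$. For this value, $O_\alpha$ reaches $\theta=\pi/2$ with $\beta=0$. This means that $g_\alpha>0$ in $(\alpha,\pi/2]$ and $g_\alpha'(\pi/2)=0$. We extend $g_\alpha$ by zero to $[0,\alpha]$ and then by even reflection about $\pi/2$. The resulting function $u$ is of class $C^1(\R^4)$. The field $V_u$ is continuous, so $\Div V_u=\chi_{\{u>0\}}$ holds weakly across the cone, the hyperplane $\{z=0\}$ and the origin. Adding variables on which $u$ does not depend, we have proved:

\begin{theorem}\label{cone}
Let $1<p<2$ and $n\ge4$. There are $\alpha\in(0,\pi/2)$ and a global solution $u$ of {\rm(\ref{obst})}, homogeneous of degree $p'$, such that
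$$\{u=0\}=\{x\in\R^n:\ x_1^2+x_2^2+x_3^2\le x_4^2\tan^2\alpha\}.$$
In particular, the contact set has positive density at the origin and is not convex, and the free boundary is not a topological hypersurface near the origin.
\end{theorem}

\end{document}
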